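\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\renewcommand{\d}{\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E^3}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fff}{\mathrm{I}}
\newcommand{\sff}{\mathrm{I\!I}}
\newcommand{\tff}{\mathrm{I\!I\!I}}
\newcommand{\xb}{\mathbf{x}}
\newcommand{\nb}{\mathbf{n}}
\newcommand{\vb}{\mathbf{v}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Ovaloids with prescribed second fundamental form]
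{On ovaloids with prescribed second fundamental form or shape operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An ovaloid in Euclidean $3$-space is determined up to congruence by its first fundamental form. It is shown here that the corresponding statement for the second fundamental form is false: there are two noncongruent $C^\infty$ ovaloids whose second fundamental forms coincide. They are obtained from an infinitesimal deformation of a real-analytic ovaloid of revolution. The equation for a single surface with given second fundamental form is never elliptic, but the equation for a pair of surfaces turns out to be subelliptic at this deformation.

For the shape operator the answer is the opposite one. An ovaloid that contains no piece of a round sphere is determined by its shape operator, and this hypothesis cannot be dropped.
\end{abstract}

\maketitle
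\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{The fundamental forms of an ovaloid}
An \emph{ovaloid} is a smooth embedding $\xb:S^2\to\E$ with positive Gau{\ss} curvature. If $\nb$ is its outward unit normal, the three quadratic forms
\[
\fff=\d\xb\cdot\d\xb,\qquad \sff=\d\nb\cdot\d\xb,\qquad \tff=\d\nb\cdot\d\nb
\]
are Riemannian metrics on $S^2$, and the shape operator is $S=\fff^{-1}\sff$. By Bonnet's theorem, the pair $(\fff,\sff)$ determines $\xb$ up to congruence. By Cohn-Vossen's theorem, $\fff$ alone does so. The form $\tff$ always has curvature~$1$ and says nothing about the shape of the surface. This article settles the uniqueness question for the two remaining objects, $\sff$ and $S$.

\subsection{Prescribed second fundamental form}
Cartan~\cite{Ca} proved that every nondegenerate real-analytic quadratic form is locally a second fundamental form. The characteristics of his system are the roots of a real binary cubic, so the system is never elliptic. Bryant~\cite[\S1.4]{Br} drew attention to the lack of smooth and global results for this problem. He later treated the analogous local problem for Hessian metrics by hyperbolic methods~\cite{Br2}.

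The known congruence theorems for ovaloids use additional information. Grove~\cite{Gr} showed that $\sff$ together with the Gau{\ss} curvature determines an ovaloid; see~\cite{AEG} for another proof. Schneider~\cite{Sc} showed that an ovaloid on which $\sff$ has constant curvature is round, so that the spheres are determined by $\sff$ alone. Further work on the geometry of $\sff$ can be found in~\cite{Er,Si,Ve}. Whether $\sff$ determines every ovaloid seems to have remained open.

\subsection{Prescribed shape operator}
The local theory of surfaces that share a shape operator is due to Finikoff, Gambier, Cartan, Ferapontov and Bryant; see~\cite{Br,Fe}. There are many such surfaces. For instance, a small umbilic-free piece of a triaxial ellipsoid can lie in a $3$-parameter family of them, and Bryant constructs further ovaloids with this property, stressing that it is only a local one. The global question was taken up in~\cite{SVVW,SVWW}, chiefly for surfaces of revolution.

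\subsection{New results}
The main result is Theorem~\ref{thm:main}:
\begin{quote}
\emph{There exist $C^\infty$ ovaloids $\xb_+,\xb_-:S^2\to\E$ that have the same second fundamental form and whose images are not congruent.}
\end{quote}
Noncongruent closed surfaces sharing other parts of the data $(\fff,\sff)$ have been found recently: the Bonnet tori of~\cite{BHS} and the isometric tight surfaces of~\cite{GQRZ}. Those examples have positive genus and regions of negative curvature. The present ones are strictly convex.

The second result is Theorem~\ref{thm:shape}:
\begin{quote}
\emph{Two ovaloids with the same shape operator are congruent, provided that their umbilics are nowhere dense.}
\end{quote}
In particular, none of the local deformations of the ovaloids in~\cite{Br} extends nontrivially to the closed surface. The proof is short. It combines the affine structure on the space of realizations, found in~\cite{Br,Fe}, with the Gau{\ss}--Bonnet theorem.

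\subsection{The method}
It is classical that an infinitesimal bending $\vb$ of $\xb$ gives isometric surfaces $\xb\pm\eps\vb$. For $\sff$ the corresponding statement holds only approximately, and correcting the error is the main difficulty. The idea is to correct both surfaces at once. The resulting underdetermined system has two characteristic cubics. When they satisfy H\"ormander's bracket condition, Kohn's subelliptic estimate and the Nash--Moser theorem apply (\S\ref{sec:analysis}).

It then remains to find a suitable infinitesimal deformation. On an ovaloid of revolution, each Fourier mode satisfies an ordinary differential equation that is singular at the poles and at the equator. In \S\ref{sec:rev} the profile curve is treated as a control, and is chosen so that the modes $3$ and $6$ both have global analytic solutions. In \S\ref{sec:pairs} a combination of these two is shown to have the required properties.

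\section{The Differential Analysis}\label{sec:analysis}

\subsection{The shape operator}
Suppose that two ovaloids have the same shape operator. Near a nonumbilic point, choose principal coordinates $(x,y)$, let $\kappa_1,\kappa_2$ be the principal curvatures, and put
\[
\alpha=\frac{(\kappa_1)_y}{\kappa_2-\kappa_1},\qquad \beta=\frac{(\kappa_2)_x}{\kappa_1-\kappa_2}.
\]
For a metric $\d x^2/a+\d y^2/b$, the Codazzi and Gau{\ss} equations read
\begin{equation}\label{eq:GC}
\begin{gathered}
a_y=-2\alpha a,\qquad b_x=-2\beta b,\\
(\beta_x+\beta^2)a+\tfrac12\beta a_x+(\alpha_y+\alpha^2)b+\tfrac12\alpha b_y=-\kappa_1\kappa_2 .
\end{gathered}
\end{equation}
As observed in~\cite{Br,Fe}, these equations are affine in $(a,b)$.

\begin{theorem}\label{thm:shape}
Let $\xb_0,\xb_1:S^2\to\E$ be ovaloids with the same shape operator~$S$. If the umbilics of $S$ are nowhere dense, then $\xb_0$ and $\xb_1$ differ by an isometry of~$\E$.
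\end{theorem}

\begin{proof}
For $0\le s\le1$, define a smooth metric $\fff_s$ on $S^2$ by $\fff_s^{-1}=(1-s)\fff_0^{-1}+s\,\fff_1^{-1}$. By~\eqref{eq:GC}, its curvature is $\det S$ at nonumbilic points, and hence everywhere. If $1+\lambda_1$ and $1+\lambda_2$ are the eigenvalues of $\fff_1^{-1}\fff_0$, the Gau{\ss}--Bonnet theorem gives
\[
4\pi=\int_{S^2}\frac{\det S\ \d A_0}{\sqrt{(1+s\lambda_1)(1+s\lambda_2)}}\qquad(0\le s\le1).
\]
The integrand is positive and logarithmically convex in $s$, strictly so wherever $(\lambda_1,\lambda_2)\ne(0,0)$. Therefore $\fff_0=\fff_1$. Then $\sff_0=\sff_1$ as well, and Bonnet's theorem applies.
\end{proof}

\begin{remark}[Spherical pieces]
The hypothesis is needed (compare~\cite{SVVW,SVWW}). Take an ovaloid of revolution with an equatorial plane of symmetry, and let $s\in[0,1]$ be the sine of the angle between the normal and the axis. Its principal radii have the form $R(s)$ and $(sR(s))'$. Choose $R$ close to~$1$, nonconstant, and constant near $s=0$ and $s=1$. For $c$ near~$1$, the functions $R(cs)$ give noncongruent ovaloids. Their shape operators are identified by a diffeomorphism that rescales $s$ outside the spherical parts.
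\end{remark}

\subsection{The variation of the second fundamental form}
Let $\xb$ be an ovaloid and write $h=\sff$. Differentiating $h=\d\nb\cdot\d\xb$ shows that the Levi-Civita connection $\nabla^h$ is the mean of $\nabla^{\fff}$ and $\nabla^{\tff}$. Put
\[
Q=\nabla^{\fff}-\nabla^h=\nabla^h-\nabla^{\tff},
\]
and for a covector $\omega$ write $Q(\omega)$ for the quadratic form $\omega(Q(\cdot,\cdot))$. The variation of $\sff$ in the direction $\d\xb(Y)+f\nb$ is $\cL_Yh-\nabla^{\fff}\d f+f\,\tff$. Every variation can be written uniquely as
\[
\Psi_{\xb}(\alpha,f)=\d\xb\bigl(h^{-1}(\alpha+\tfrac12\d f)\bigr)+f\nb
\]
with $\alpha$ a $1$-form. This substitution lowers the order of the linearization:
\begin{equation}\label{eq:D}
D\sff_{\xb}\bigl(\Psi_{\xb}(\alpha,f)\bigr)=\cD_{\xb}(\alpha,f):=2\sym\nabla^h\alpha+Q(\d f)+f\,\tff .
\end{equation}
Let $V$ be the vector corresponding to $\omega$ under a fixed real-analytic area form, so that $\omega(V)=0$. The symmetric products of $\omega$ with $1$-forms are exactly the quadratic forms that vanish on $V$. Thus the determinant of the symbol of $\cD_{\xb}$ is, up to a nonvanishing factor, the cubic
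\[
p(\omega)=\omega\bigl(Q(V,V)\bigr).
\]

An \emph{infinitesimal deformation} of $\xb$ is a map $\vb:S^2\to\R^3$ with $D\sff_{\xb}(\vb)=0$. Let $\dot Q$ and $\dot\tff$ be the variations of $Q$ and $\tff$ in the direction $\vb$, and define a second cubic by
\[
q(\omega)=\omega\bigl(\dot Q(V,V)\bigr).
\]

\subsection{The equation for a pair}
Consider
\[
F(\xb,\vb,\eps)=\frac{\sff_{\xb+\eps\vb}-\sff_{\xb-\eps\vb}}{2\eps},\qquad F(\xb,\vb,0)=D\sff_{\xb}(\vb).
\]
Let the subscripts $\pm$ refer to $\xb\pm\eps\vb$. Given a $1$-form $\alpha$ and functions $f,\tilde f$, define a variation of $(\xb,\vb)$ by
\begin{equation}\label{eq:subst}
\delta\xb\pm\eps\,\delta\vb=\Psi_\pm(\pm\eps\alpha,\ \tilde f\pm\eps f).
\end{equation}
By~\eqref{eq:D}, the corresponding variation of $F$ is
\begin{equation}\label{eq:L}
L(\alpha,f,\tilde f)=\frac{\cD_++\cD_-}2(\alpha,f)+\frac{\cD_+-\cD_-}{2\eps}(0,\tilde f).
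\end{equation}
The expressions for $F$, $\delta\xb$, $\delta\vb$ and $L$ are real-analytic in $\eps$ and in the jets of $\xb$ and $\vb$, and they are even in $\eps$. They will be regarded as functions of $e=\eps^2$, defined for all real $e$ near~$0$.

The operator $L$ has order one, with four unknowns and three equations. At $e=0$ it is
\[
L_0(\alpha,f,\tilde f)=\cD_{\xb}(\alpha,f)+\dot Q(\d\tilde f)+\tilde f\,\dot\tff ,
\]
and two of the $3\times3$ minors of its symbol are $p$ and $q$. Norms and adjoints will be taken with respect to the round metric.

\subsection{The bracket condition}
\begin{definition}
The cubics $p,q$ satisfy the \emph{bracket condition} if the functions $p/|\omega|^2$ and $q/|\omega|^2$ and their iterated Poisson brackets have no common zero on $T^*S^2\setminus0$.
\end{definition}

An arc in $S^2$ is \emph{characteristic} for a cubic if the cubic vanishes on its conormal.

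\begin{lemma}\label{lem:bracket}
Real-analytic cubics $p,q$ satisfy the bracket condition if
\begin{enumerate}
\item[(i)] there is no point of $S^2$ at which both vanish identically;
\item[(ii)] no analytic arc is characteristic for both;
\item[(iii)] there is no $\omega\ne0$ at which $p=q=0$ and both $\d p$ and $\d q$ are multiples of the tautological $1$-form.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the two functions and all their brackets vanish at $\omega$. By~(iii), one of them has a Hamiltonian vector field that is not radial at $\omega$. That function vanishes along its own trajectory through $\omega$. The other vanishes there to infinite order, hence identically. If the base point of the trajectory moves, Euler's identity shows that the trajectory is conormal to its projection, contrary to~(ii). If not, the trajectory sweeps out an interval of directions in one fiber, contrary to~(i).
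\end{proof}

\subsection{From a deformation to a pair}
Let $\Z_3$ act on $S^2$ and on $\E$ by rotations about the vertical axis.

\begin{proposition}\label{prop:NM}
Let $\xb$ be an ovaloid and $\vb$ an infinitesimal deformation, both $\Z_3$-equivariant. Suppose that $p,q$ satisfy the bracket condition and that $L_0^*T=0$ has no nonzero smooth $\Z_3$-invariant solution. Then, for small $\eps>0$, there are equivariant ovaloids $\xb_\pm$ with $\sff_{\xb_+}=\sff_{\xb_-}$ and
\[
\xb_\pm=\xb\pm\eps\vb+O(\eps^2)\qquad\text{in }C^\infty .
\]
\end{proposition}

\begin{proof}
Let $L$ be the operator~\eqref{eq:L} for equivariant data in a small $C^N$-neighborhood of $(\xb,\vb,0)$, with $N$ large and fixed. All constants below are uniform on this neighborhood. Write $\|\cdot\|_s$ for the Sobolev norms, $\|\cdot\|=\|\cdot\|_0$, and $|L|_s$ for the $C^s$-norm of the coefficients of $L$.

\emph{The subelliptic estimate.} This is Kohn's argument~\cite{Ko}. Put $[T]=\|L^*T\|+\|T\|$. Multiply the two relevant $3\times3$ blocks of the symbol of $L^*$ by their adjugates and by $|\omega|^{-2}$. This produces pseudodifferential operators $A_1,A_2$ of order one with $\|A_jT\|\le C[T]$. Their principal symbols can be taken to be real scalars, close to $p/|\omega|^2$ and $q/|\omega|^2$.

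Suppose that $B$ has order one and real scalar principal symbol, and that $\|BT\|_{\delta-1}\le C[T]$, where $0<\delta\le1$. Let $\Lambda=(1+\nabla^*\nabla)^{1/2}$ and $R=\Lambda^{\delta-2}[A_j,B]$, which has order $\delta-1$. Then
\[
\|[A_j,B]T\|^2_{\delta/2-1}=(BT,A_j^*RT)-(A_jT,B^*RT)\le C[T]^2,
\]
because $A_j^*R-RA_j$ and $B^*R-RB$ have order $\delta-1$. So $i[A_j,B]$ satisfies the hypothesis on $B$, with $\delta/2$ in place of $\delta$. By the bracket condition and compactness, a fixed finite set of iterated commutators forms an elliptic system. Hence, for some $\delta>0$,
\begin{equation}\label{eq:sub}
\|T\|_\delta\le C\bigl(\|L^*T\|+\|T\|\bigr).
\end{equation}
Only finitely many symbol seminorms have been used, so the estimate is uniform.

Applying~\eqref{eq:sub} to mollifications of $\Lambda^sT$ shows that every $L^2$ solution of $L_0^*T=0$ is smooth. By Rellich's theorem and the second hypothesis, the neighborhood can therefore be shrunk so that
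\begin{equation}\label{eq:inj}
\|T\|\le C\|L^*T\|\qquad\text{for all invariant }T.
\end{equation}

\emph{A tame right inverse.} Following~\cite{KN}, for $\gamma>0$ and a smooth invariant tensor $U$, solve the elliptic equation
\[
(LL^*+\gamma\nabla^*\nabla)T=U
\]
for invariant $T$. By~\eqref{eq:inj} this is uniquely solvable, and $\|T\|+\|L^*T\|\le C\|U\|$. Let $Z$ be a product of at most $s$ Lie derivatives along infinitesimal rotations of $S^2$. Pair the equation with $Z^*ZT$. Since $Z$ commutes with $\nabla$, the term containing $\gamma$ is nonnegative, and
\[
\|ZL^*T\|^2\le(ZU,ZT)+(ZL^*T,[Z,L^*]T)-([Z,L]L^*T,ZT).
\]
By the interpolation inequalities, both commutators satisfy a bound of the form $\|[Z,L]P\|\le C_s(\|P\|_s+|L|_{s+1}\|P\|)$. Summing over $Z$ gives
\[
\|L^*T\|_s\le C_s\bigl(\|U\|_s+\|T\|_s+|L|_{s+1}\|U\|\bigr).
\]
By~\eqref{eq:sub} applied to each $ZT$, the same bound holds for $\|T\|_{s+\delta}$. Interpolation absorbs the term $\|T\|_s$, leaving
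\[
\|T\|_s\le C_s\bigl(\|U\|_s+(1+|L|_{s+1})\|U\|\bigr)
\]
uniformly in $\gamma$. Let $\gamma\to0$. Then $LL^*$ is invertible on smooth invariant tensors, with tame estimates. The resolvent identity shows that the inverse is continuous in the data, and it follows that it is a smooth tame family~\cite[II.3.1.1]{Ha}. Composing $L^*(LL^*)^{-1}$ with~\eqref{eq:subst} gives a smooth tame right inverse for the derivative of $F$ in $(\xb,\vb)$.

\emph{The nonlinear equation.} The Nash--Moser theorem in the form~\cite[III.1.1.3]{Ha} says that a smooth tame map between tame Fr\'echet spaces, whose derivative has a smooth tame family of right inverses, has a smooth tame local right inverse through any given point. Apply it to $(\xb,\vb,e)\mapsto(F,e)$ on equivariant maps. The result is a smooth curve $(\xb_e,\vb_e)$ through $(\xb,\vb)$ with $F(\xb_e,\vb_e,e)=0$. For $e=\eps^2$, take $\xb_\pm=\xb_e\pm\eps\vb_e$.
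\end{proof}

\section{Integrating the Equations on an Ovaloid of Revolution}\label{sec:rev}

\subsection{The ovaloids}
From now on $g$ is the round metric, $\nabla$ is its connection, and $\xb$ is parametrized by its normal, so that $\tff=g$. Recall that a symmetric tensor on $S^2$ satisfies the Codazzi equation for $g$ if and only if it has the form $\nabla\d u+ug$. If it is positive definite, it is the second fundamental form of the ovaloid $\nabla u+u\nb$.

Use Mercator coordinates $(t,\theta)$, with a prime denoting $\d/\d t$, and put
\[
m=-\tanh t,\qquad m'=m^2-1,\qquad g=-m'(\d t^2+\d\theta^2).
\]
The nonzero Christoffel symbols are $\Gamma^t_{tt}=\Gamma^\theta_{t\theta}=-\Gamma^t_{\theta\theta}=m$.

Let $a$ be a positive real-analytic function on $[0,1]$. It will be evaluated at $m^2$, and $\dot a$ denotes its derivative in that variable. Put
\[
\rho=1-m'a,\qquad R=\exp\Bigl(-\frac12\int_0^{m^2}\!a\Bigr),\qquad
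h=R\,(g+a\,\d m^2)=-m'R\,(\rho\,\d t^2+\d\theta^2).
\]
Then $h$ is an analytic metric on $S^2$. The Codazzi equation for it is $(\log h_{\theta\theta})'=m(1+\rho)$, which holds. So $h$ is the second fundamental form of an analytic, nonspherical ovaloid of revolution $\xb$, symmetric in its equator.

The nonzero components of $Q=\nabla^h-\nabla$ are
\begin{equation}\label{eq:Q}
Q^t_{tt}=\frac{\rho'}{2\rho}+\frac{m(\rho-1)}2,\qquad
Q^\theta_{t\theta}=\rho\,Q^t_{\theta\theta}=\frac{m(\rho-1)}2 .
\end{equation}
Write $V=V_1\partial_t+V_2\partial_\theta$ and $\omega=V_1\,\d\theta-V_2\,\d t$. This rescales $p$ and $q$ by a harmless positive factor, and gives
\begin{equation}\label{eq:p}
p=\frac{m(\rho-1)}{2\rho}\,V_2\,(WV_1^2-V_2^2),\qquad W=\rho-2-2m'\,\frac{\dot a}a .
\end{equation}
Note that $W\to-1$ at the poles.

\begin{definition}
The function $a$ is \emph{admissible} if $a(0)$ and $a(1)$ lie in $(\frac23,1)$ and $W<0$ on the equator.
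\end{definition}

These are open conditions, and $a\equiv\frac45$ satisfies them. Only admissible functions will be used.

\subsection{Separation of variables}
For a vector field $X$ and a function $w$, the variation
\begin{equation}\label{eq:v}
\vb=\d\xb(X)-(\nabla w+w\nb)\qquad\text{has}\qquad D\sff_{\xb}(\vb)=\cL_Xh-(\nabla\d w+wg).
\end{equation}
Thus $X$ gives an infinitesimal deformation exactly when $\cL_Xh$ is a Codazzi tensor. Let $N=\cL_X\nabla$. Applying $\cL_X$ to the Codazzi equation for $h$ shows that this is the condition that $h(N(\cdot,\cdot),\cdot)$ be totally symmetric. The deformation then fixes $h$ and varies $\tff$ by $\cL_Xg$, so that $\dot Q=-N$.

Take $k\in\{3,6\}$ and
\[
X=\xi(t)\cos k\theta\,\partial_t+\eta(t)\sin k\theta\,\partial_\theta .
\]
The components of $N$ are
\begin{align*}
N^t_{tt}&=(\xi'+m\xi)'\cos k\theta,& N^t_{t\theta}&=E\sin k\theta,& N^t_{\theta\theta}&=D\cos k\theta,\\
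N^\theta_{tt}&=(\eta''+m\eta')\sin k\theta,& N^\theta_{t\theta}&=(k\eta'+(m\xi)')\cos k\theta,& N^\theta_{\theta\theta}&=H\sin k\theta,
\end{align*}
where
\[
D=m\xi'-(k^2+m')\xi-2mk\eta,\quad E=-k\xi'-m\eta',\quad H=m\eta'-k^2\eta-2mk\xi .
\]
The symmetry condition consists of the two equations
\begin{equation}\label{eq:two}
\eta''+m\eta'=\rho E,\qquad k\eta'+(m\xi)'=\rho D .
\end{equation}
Put $\zeta=aD$. Solve the second equation for $\eta'$, differentiate, and use the first. This turns~\eqref{eq:two} into an equivalent first order system for $y=(\xi,\eta,\zeta)$:
\begin{equation}\label{eq:sys}
\begin{aligned}
m\xi'&=(k^2+m')\xi+2mk\eta+\zeta/a,\\
k\eta'&=-(k^2+2m')\xi-2mk\eta-m'\zeta,\\
\zeta'&=-2m\zeta+kaE-2(\xi'+2m\xi+k\eta).
\end{aligned}
\end{equation}
For a solution, put $C=2\rho D-(\xi'+m\xi)'$. The associated cubic is given by
\begin{equation}\label{eq:q}
-q=\bigl(\rho E\,V_1^3+(H-2E)V_1V_2^2\bigr)\sin k\theta+\bigl(C\,V_1^2V_2-D\,V_2^3\bigr)\cos k\theta .
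\end{equation}
A subscript on $C$, $D$, $E$ will indicate the value of $k$.

\subsection{The pole and the equator}\label{ssec:ends}
Let $r=e^{-t}$, so that $z=re^{i\theta}$ is a conformal coordinate at the north pole. The coefficients of~\eqref{eq:sys} are analytic in $r^2$ near $r=0$. The limiting system at $r=0$ has the solutions $r^\nu e_\nu$, where
\[
e_\nu=\bigl(\nu+2,\ k,\ a(1)\,\nu(\nu+2-k^2)\bigr),\qquad \nu=k-2,\ \ -2/a(1),\ \ -k-2 .
\]
The middle exponent lies in $(-3,-2)$. Let $y_k^\infty$ be the solution of~\eqref{eq:sys} that equals $r^{k-2}$ times a power series in $r^2$ with constant term $e_{k-2}$. Its vector field is analytic at the pole, since
\begin{equation}\label{eq:pole}
X(z)=-\tfrac12z\bigl((\xi+\eta)e^{-ik\theta}+(\xi-\eta)e^{ik\theta}\bigr)=-k\bar z^{\,k-1}+O(r^{k+1}).
\end{equation}
For this solution $E\sim k(k-2)(k-1)r^{k-2}$, so $E\not\equiv0$. For $k=3$, let $\Pi$ be the plane of solutions that are $O(r^{-2/a(1)})$. It contains $y_3^\infty$.

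At the equator the system has the form $ty'=M(t)y$ with $M$ analytic. The matrix $M(0)$ has kernel $\{(k^2-1)\xi+\zeta/a=0\}$, and its remaining eigenvalue is $1+2/a(0)\in(3,4)$. So each vector in the kernel is the initial value of a unique analytic solution. There is also a line of solutions on $t>0$ that are $O(t^{1+2/a(0)})$. For $k=3$, let $y^*$ span this line.

The system is invariant under $(t,\xi,\eta,\zeta)\mapsto(-t,-\xi,\eta,-\zeta)$. Two analytic solutions will be used. In the formulae that follow, $a$ and $\rho=1+a$ are evaluated at the equator.

For $k=6$, let $y_6^0$ have initial value $(0,1,0)$. Its vector field is even under reflection in the equator; $E_6$ is even, while $C_6$ and $D_6$ are odd. From~\eqref{eq:sys},
\begin{equation}\label{eq:even}
\xi'(0)=-k\rho,\qquad \zeta'(0)=k\rho(k^2a+2)-2k\ne0,\qquad E_6(0)=k^2\rho\ne0 .
\end{equation}

For $k=3$, let $y_3^0$ have initial value $(1,0,-a(k^2-1))$. Its vector field is odd; $E_3$ is odd, while $C_3$ and $D_3$ are even. Here $k\eta'(0)=1-\rho(k^2-1)\ne0$, and
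\[
E_3'(0)=\eta'(0)-k\xi''(0),\qquad C_3(0)=1-2\rho(k^2-1)-\xi''(0).
\]
Consequently
\begin{equation}\label{eq:odd}
D_3(0)=1-k^2\ne0,\qquad k^2C_3(0)-kE_3'(0)=(k^2-1)(1+\rho-2\rho k^2)\ne0 .
\end{equation}

By the usual fixed point construction at a regular singular point, $y_k^\infty$, $\Pi$, $y_k^0$ and $\R y^*$ are defined also for $a$ of class $C^N$, with $N$ large, and depend smoothly on $a$. Away from the two singular points, the flow of~\eqref{eq:sys} is continuous under $L^1$-convergence of functions $a$ with fixed positive upper and lower bounds.

Call $a$ \emph{matched} if $y_k^\infty$ is proportional to $y_k^0$ for both $k=3$ and $k=6$. In that case, by reflection, each of these solutions defines an analytic vector field on all of $S^2$.

\subsection{The profile as a control}
Write~\eqref{eq:sys} as
\[
y'=(G_0+aG_1+a^{-1}G_2)\,y,
\]
where the matrices $G_i$ depend only on $t$ and $k$. Introduce the linear form
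\[
\sigma=\frac{k^2}m\bigl((k^2+m')\xi+2mk\eta\bigr)-m\bigl((k^2+2m')\xi+2mk\eta+m'\zeta\bigr),
\]
so that
\begin{equation}\label{eq:E}
kE=-\sigma-k^2\zeta/(am).
\end{equation}
The coefficient of $\xi$ in $\sigma$ is $(k^2(k^2-1)-2m^2m')/m\ne0$. Hence $(\sigma,\zeta,\eta)$ are linear coordinates on $\R^3$ for each $t>0$.

The matrix $G_1$ is the vector field $-\sigma\partial_\zeta$, and $G_2$ is $m^{-1}\zeta(\partial_\xi-2\partial_\zeta)$. Both preserve $\eta$, and on $(\sigma,\zeta)$ they act by
\begin{equation}\label{eq:G}
G_1=\begin{pmatrix}mm'&0\\-1&0\end{pmatrix},\qquad
m^2G_2=\begin{pmatrix}0&k^2(k^2-1)\\0&-2m\end{pmatrix}.
\end{equation}
Freeze $t=t_0$, and regard each $G_i$ as a pair of $2\times2$ matrices, one for each $k$. A \emph{product} will mean a map
\[
P(\tau)=\exp(\tau_nG_{i_n})\cdots\exp(\tau_1G_{i_1}),\qquad \tau_j>0,\quad i_j\in\{1,2\}.
\]
The accessibility theorem~\cite{SJ} says that some product is, at some $\tau$, a submersion into the Lie group generated by $G_1$ and $G_2$.

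\begin{lemma}\label{lem:control}
If $t_0>0$ is small enough, then for any nonzero $b_3,b_6,b_3',b_6'\in\R^2$ there are a product $P$ and a point $\tau$ such that $P(\tau)(b_3,b_6)=(b_3',b_6')$ and the image of $\d P\,P^{-1}$ at $\tau$ contains $\slt\oplus\slt$.
\end{lemma}

\begin{proof}
Replace $G_2$ by its positive multiple $m^2G_2$, and first put $m=0$ in~\eqref{eq:G}. Since $k^2(k^2-1)$ takes different nonzero values for $k=3$ and $k=6$, the two generators generate $\slt\oplus\slt$. Their sum is elliptic in both factors, so its flow is recurrent. As in~\cite{JS}, the closure of the semigroup of products therefore contains $\exp(s(G_1+G_2))$ for all real $s$. By the Lie product formula it contains each $\exp(sG_i)$, and so it is all of $\SL_2\times\SL_2$.

Let $O$ be a nonempty open set of elements attained submersively. For any group element $\gamma$, the open set $O^{-1}\gamma$ contains the value of a product. So every $\gamma$ is attained submersively.

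By the implicit function theorem and compactness, for all small $m$ any $(b_3,b_6)$ can be carried to any $(b_3',b_6')$ when the four lengths lie in $[\frac12,2]$. The action commutes with separate rescalings of $b_3$ and $b_6$. Iterating, one can drop the restriction on the lengths.

Finally, for small $m$ the traceless parts of the generators still generate $\slt\oplus\slt$. Taking commutators shows that the Lie algebra of $G_1,G_2$ contains $\slt\oplus\slt$. Begin with a product furnished by the accessibility theorem, and follow it by one that reaches $(b_3',b_6')$.
\end{proof}

Let $\cF$ be the product of the manifold of flags in $\R^3$ with $\R\mathrm P^2$, and put
\[
\Phi(t)=\bigl(\R y_3^\infty(t)\subset\Pi(t),\ \R y_6^\infty(t)\bigr)\in\cF .
\]
Fix $t_1>0$. The matrices $G_1-a^{-2}G_2$ at time $t$ define a tangent vector to $\cF$ at $\Phi(t)$. Let $\Omega(t)$ be this vector, carried to $\Phi(t_1)$ by the flow of~\eqref{eq:sys}. A variation $\delta a$ with compact support in $t_1<t<\infty$ changes $\Phi(t_1)$ by $-\int\delta a\,\Omega\,\d t$.

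Call $a$ \emph{regular} if the vectors $\Omega(t)$, $t>0$, span the tangent space of $\cF$. This condition is open and independent of $t_1$. For regular analytic $a$, the vectors $\Omega(t)$ with $t$ in any open interval already span.

\begin{lemma}\label{lem:match}
There is an admissible real-analytic $a$ that is matched and regular.
\end{lemma}

\begin{proof}
Start with $a\equiv\frac45$. By \S\ref{ssec:ends}, neither $\eta$ nor $\zeta$ vanishes identically on any of the four solutions $y_k^0,y_k^\infty$. As $t\to\infty$, the line $\{\sigma=\zeta=0\}$ for $k=3$ tends to $\R e_0$, while $\Pi(t)$ tends to the span of $e_1$ and $e_{-5/2}$. These three vectors are independent. By analyticity, there is therefore a $t_0$ as in Lemma~\ref{lem:control} at which $\eta\zeta\ne0$ for all four solutions and $\Pi(t_0)$ does not contain $\{\sigma=\zeta=0\}$.

Normalize the four vectors at $t_0$ by $\eta=1$. The flag for $k=3$ is then described by a vector $b\in\R^2$ and a covector $\beta$ with $\beta(b)=-1$. The group $\SL_2$ acts simply transitively on such pairs. Hence the $\SL_2\times\SL_2$-orbit of $\Phi(t_0)$ is open in $\cF$.

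Lemma~\ref{lem:control} gives a product with $P(\tau^0)y_k^0(t_0)=y_k^\infty(t_0)$, such that
\begin{equation}\label{eq:subm}
\tau\mapsto P(\tau)^{-1}\Phi(t_0)
\end{equation}
is a submersion at $\tau^0$. One may assume that $n\ge2$ and that the indices $i_j$ alternate. Restrict $\tau$ to a small $4$-dimensional disk through $\tau^0$ on which the two lines in~\eqref{eq:subm} serve as coordinates.

For small $\delta>0$, modify $a$ on consecutive $t$-intervals of lengths $\delta\tau_1,\dots,\delta\tau_n$ beginning at $t_0$. On the $j$-th interval put $a=1/\delta$ if $i_j=1$, and $a=\delta$ if $i_j=2$. As $\delta\to0$, the flow across the $j$-th interval tends to $\exp(\tau_jG_{i_j})$, uniformly in $\tau$. Regard the resulting step function as a function of $m^2$, extend it to $\R$ by $\frac45$, and convolve it with a Gaussian.

As the Gaussian narrows, these positive analytic functions converge to the step function boundedly in $L^1$, and in $C^\infty$ near $0$ and $1$. Thus, if $\delta$ is small and the Gaussian is then narrow enough, they are admissible. Moreover, their $\Phi(t_0)$ is uniformly close to~\eqref{eq:subm}, and their $y_k^0(t_0)$ is close to the original one. By Brouwer's degree, one of them is matched.

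Near each switch between $\delta$ and $1/\delta$, this function takes both of the values $1$ and $2$. The corresponding vectors $\Omega$ come from $G_1-G_2$ and $G_1-\frac14G_2$. Their span thus contains approximations to the transports of both $G_1$ and $G_2$ from each switch. These include approximations to all the partial derivatives of~\eqref{eq:subm}, so the function is regular.
\end{proof}

\begin{proposition}\label{prop:profile}
There is an admissible, matched, real-analytic $a$ such that
\begin{enumerate}
\item[(a)] $y^*\notin\Pi$;
\item[(b)] at every zero of $W$, none of $W'$, $E_3$, $C_3$ vanishes.
\end{enumerate}
\end{proposition}

\begin{proof}
Start with the function of Lemma~\ref{lem:match}. Choose a compact interval $J\subset(0,\infty)$ that contains the positive zeros of $W$ for all nearby functions, and choose $0<t_1<\min J$.

For $t\in J$, smooth variations $\delta a$ with compact support in $(t_1,\infty)$ can prescribe independently the $2$-jet of $\delta a$ at $t$, the variation of $\Phi(t)$, and the variation of $\Phi(t_1)$. Indeed, first choose the jet. Then adjust $\Phi(t)$ by a variation supported in $(t,\infty)$, and finally adjust $\Phi(t_1)$ by one supported in $(t_1,t)$. Regularity makes both adjustments possible. None of these variations changes $y_k^0(t_1)$ or $\R y^*(t_1)$.

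Polynomials are dense in $C^N[0,1]$, and $J$ is compact. So there is a finite-dimensional family, obtained by adding to $a$ small polynomials of bounded degree, with the following properties. The matched members form a manifold $\cN$. The map
\begin{equation}\label{eq:ev}
\cN\times J\to J\times\R^3\times\R\mathrm P^2,\qquad(a,t)\mapsto\bigl(t,\ a,\dot a,\ddot a,\ \R y_3^\infty(t)\bigr)
\end{equation}
is a submersion. Finally, along $\cN$ the plane $\Pi$ can be turned about $y_3^\infty$ at a nonzero rate relative to $y^*$. Since $y^*$ is not proportional to $y_3^0$, the last property shows that (a) holds on a nonempty open subset of $\cN$.

Condition (b) fails on a subset of the target of~\eqref{eq:ev} that is semialgebraic when $m$ is used in place of $t$. It has codimension at least~$2$, as follows. The equation $W=0$ determines $\dot a$, and $W'=0$ then determines $\ddot a$. By~\eqref{eq:E}, $E$ is a nonzero linear form in $y$. On $W=0$, the system~\eqref{eq:sys} expresses $C$ as a linear form in $y$ with coefficients rational in $m$ and $a$. There $\dot a/a=(\rho-2)/(2m')$ stays bounded as $a\to0$, so that
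\[
C=-\frac{\zeta'}{am}+O(1/a)=\frac{2\zeta}{a^2m^2}+O(1/a).
\]
Thus $C$ does not vanish identically on $W=0$.

The preimage of this subset in $\cN\times J$ therefore projects to a null set in $\cN$. Outside this null set, (b) holds for $t>0$, and by symmetry for $t<0$.
\end{proof}

\section{The Construction of the Pairs}\label{sec:pairs}

Fix $a$ as in Proposition~\ref{prop:profile}. Let $X_3$ be the analytic vector field on $S^2$ defined by $y_3^0$. Let $X_6$ be the one defined by $y_6^0$, rotated so that $6\theta$ is replaced by
\[
\psi=6\theta+\pi/4 .
\]
For a small constant $c\ne0$, let $\vb$ be the infinitesimal deformation~\eqref{eq:v} given by $X=X_3+cX_6$, where $w$ contains only the modes $3$ and $6$. It is analytic and $\Z_3$-equivariant. Its cubic $q$ is the corresponding combination of the cubics~\eqref{eq:q}.

\subsection{The characteristics}
\begin{lemma}\label{lem:A}
For small $c\ne0$, the cubics $p,q$ satisfy the bracket condition.
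\end{lemma}

\begin{proof}
The three conditions of Lemma~\ref{lem:bracket} will be checked region by region. Note that $\sin6\theta$ and $\sin\psi$ have no common zero.

\emph{The poles.} By~\eqref{eq:pole}, $N$ at the pole is the Hessian of a nonzero multiple of $\bar z^2\partial_z+z^2\partial_{\bar z}$. So $q$ has three simple real roots there. Its fiber derivative is nonzero at each, and (i) and (iii) hold at both poles.

\emph{The equator.} Here $p=0$. By parity, the coefficients of $V_1^3$ and $V_2^3$ in $-q$ are
\[
c\rho E_6(0)\sin\psi\qquad\text{and}\qquad-D_3(0)\cos3\theta .
\]
By \eqref{eq:even} and~\eqref{eq:odd}, they have no common zero, which gives~(i). The second has isolated zeros, so no arc of the equator is characteristic for $q$.

Since $W(0)<0$, formula~\eqref{eq:p} shows that $\d p$ is a multiple of $\omega$ only when $V_1=0$ or $V_2=0$. At $V=\partial_\theta$, one has $\omega=-\d t$, and $q$ and $\partial_\theta q$ have no common zero. At $V=\partial_t$, one has $\omega=\d\theta$. If $q=0$ there, then $\sin\psi=0$, so $\sin3\theta\cos3\theta\ne0$, and
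\[
-\partial_tq=\rho E_3'(0)\sin3\theta,\qquad-\partial q/\partial V_2=C_3(0)\cos3\theta .
\]
By~\eqref{eq:odd}, these are not both zero. So (iii) holds on the equator.

\emph{The remaining points.} Here $p$ does not vanish identically, so (i) holds. Condition (iii) can fail only at a multiple root of $p$, that is, at $V=\partial_t$ on one of the finitely many circles $W=0$. For $c=0$, one has there
\[
-q=\rho E_3\sin3\theta,\qquad-\partial q/\partial V_2=C_3\cos3\theta .
\]
By Proposition~\ref{prop:profile}(b), these have no common zero. This persists for small $c$, which gives~(iii).

\emph{Characteristic arcs.} By~\eqref{eq:p}, a characteristic arc for $p$ that is not in the equator contains either an arc of a meridian or an arc of a curve $\theta'=\pm\sqrt W$ with $W>0$.

If a meridian arc is characteristic for $q$, then by analyticity
\[
E_3(t)\sin3\theta+cE_6(t)\sin\psi=0\qquad\text{for all }t.
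\]
Since $E_3$ is odd, $E_6$ is even, and neither vanishes identically, this forces $\sin3\theta=\sin\psi=0$, which is impossible.

In the other case, put $s=\pm\sqrt W$ and $V=\partial_t+s\,\partial_\theta$. By analyticity, $q$ vanishes along the curve over a whole component of $\{W>0\}$. This component ends at a simple zero $t_*$ of $W$, where the curve reaches a point $(t_*,\theta_*)$ with $t-t_*=O(s^2)$ and $\theta-\theta_*=O(|s|^3)$. Hence
\[
0=q+s\,\partial q/\partial V_2+O(s^2),
\]
where $q$ and its derivative are evaluated at $(t_*,\theta_*,\partial_t)$. Both must vanish there, and this was excluded above. So (ii) holds.
\end{proof}

\subsection{The cokernel}
\begin{lemma}\label{lem:B}
Every smooth $\Z_3$-invariant solution of $L_0^*T=0$ is zero.
\end{lemma}

\begin{proof}
Regard $T$ as a contravariant symmetric tensor, paired with quadratic forms by means of the area form of $h$. The equations are
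\begin{equation}\label{eq:adj}
\nabla^h_jT^{ij}=0,\qquad
\nabla^h_k(Q^k_{ij}T^{ij})=g_{ij}T^{ij},\qquad
\nabla^h_k(\dot Q^k_{ij}T^{ij})=\dot\tff_{ij}T^{ij}.
\end{equation}
The first two say that $T$ annihilates the range of $D\sff_{\xb}$. They are invariant under rotations, so they hold for each Fourier mode of $T$ separately. By symmetry, it is enough to work on the northern hemisphere.

\emph{The mode $T_3$ vanishes.} Let $\Theta$ be a quadratic form with compact support in $0<t<\infty$, with $\Theta_{tt},\Theta_{\theta\theta}$ proportional to $\cos3\theta$ and $\Theta_{t\theta}$ proportional to $\sin3\theta$. The condition that $\cL_Xh-\Theta$ be a Codazzi tensor is an inhomogeneous version of~\eqref{eq:sys} with $k=3$ and a compactly supported source. By Proposition~\ref{prop:profile}(a) and variation of constants, it has a solution that lies in $\Pi$ near the pole and is a multiple of $y^*$ near the equator.

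Regarded as an $\R^3$-valued $1$-form, the Codazzi tensor $\cL_Xh-\Theta$ is closed, and its Cartesian components contain only the modes $2,3,4$. It therefore has a primitive $\nabla w+w\nb$, found by integration in $\theta$. Thus
\[
\Theta=\cL_Xh-(\nabla\d w+wg).
\]
Put $\nu=-2/a(1)>-3$. Near the pole, $|X|+|\nabla w|=O(r^{\nu+1})$ and $w=O(r^{\nu+2})$. Near the equator, $|X|+|\nabla w|+|w|=O(t^2)$.

Cut off $X$ and $w$ at distance $\delta$ from the pole and from the equator, and pair the resulting tensor~\eqref{eq:v} with $T_3$. The pairing is zero. A smooth symmetric $2$-tensor of mode $3$ is $O(r)$ at the pole, so the errors caused by the cutoffs are $O(\delta^{\nu+3})+O(\delta)$. Letting $\delta\to0$ shows that $T_3$ annihilates $\Theta$. It annihilates the rotations of $\Theta$ as well, so $T_3=0$.

\emph{The tensor $T$ is flat at the pole.} Suppose not, and let $\hat T$ be its lowest order Taylor term in the coordinates $z=x_1+ix_2$, of degree $d$. At the pole $g_{ij}=4\delta_{ij}$ and, by~\eqref{eq:Q},
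\[
Q^k_{ij}=2a(1)\,(x_i\delta_{jk}+x_j\delta_{ik}+x_k\delta_{ij})+O(r^3).
\]
The first two equations of~\eqref{eq:adj} give
\[
\partial_j\hat T^{ij}=0,\qquad 2a(1)(4+d)\tr\hat T=4\tr\hat T .
\]
Since $a(1)>\frac23$, the trace vanishes. It follows that $\hat T^{\bar z\bar z}=\lambda z^d$ for some complex $\lambda\ne0$, and $\hat T$ has mode $d+2$.

At the pole, $\dot Q^z_{\bar z\bar z}$ is a nonzero real number, and the only other nonzero component of $\dot Q$ is its conjugate. So the third equation gives $\operatorname{Re}\,\partial_z(\lambda z^d)=0$, which forces $d\le1$. The case $d=0$ is excluded by $\Z_3$-invariance, and $d=1$ by $T_3=0$.

\emph{Conclusion.} For a fixed Fourier mode, the first equation of~\eqref{eq:adj} can be solved for the $t$-derivatives of $T^{tt}$ and $T^{t\theta}$. Since $Q^t_{\theta\theta}\ne0$ for $t>0$, the second can then be solved for that of $T^{\theta\theta}$. The result is a linear system of ordinary differential equations on $0<t<\infty$. Its coefficients are bounded as $t\to\infty$, because $g_{ij}$, $Q^k_{ij}$ and their $t$-derivatives are $O(r^2)$, while $|Q^t_{\theta\theta}|$ is comparable to $r^2$. By flatness, the mode decays faster than any exponential in $t$. Gronwall's inequality shows that it is zero.
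\end{proof}

\subsection{Noncongruence}
\begin{theorem}\label{thm:main}
There exist $C^\infty$ ovaloids $\xb_+,\xb_-:S^2\to\E$ such that $\sff_{\xb_+}=\sff_{\xb_-}$ and no isometry of $\E$ carries $\xb_+(S^2)$ onto $\xb_-(S^2)$. They can be taken arbitrarily $C^\infty$-close to a fixed real-analytic ovaloid of revolution.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:A} and~\ref{lem:B}, Proposition~\ref{prop:NM} applies to $(\xb,\vb)$. It gives $\Z_3$-equivariant ovaloids $\xb_\pm$ with the same second fundamental form, for all small $\eps>0$. If $u$ is the support function of $\xb$, their support functions are $u\pm\eps f+O(\eps^2)$, where
\[
f=\nb\cdot\vb=-w=f_3(t)\cos3\theta+c\,f_6(t)\cos(6\theta+\pi/4).
\]
Here $f_3$ is odd and $f_6$ is even. Neither is identically zero. Otherwise $X_3$ or $X_6$ would be a nonzero Killing field of $h$ whose $1$-jet vanishes at the pole, by~\eqref{eq:pole}.

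Suppose that the images are congruent for a sequence $\eps\to0$. Along a subsequence, the linear parts of the congruences converge to a symmetry of $\xb(S^2)$, and such a symmetry preserves the vertical axis. So each congruence carries the vertical threefold axis of $\xb_+$ to a threefold axis of $\xb_-$ that is nearly vertical. Rotations of order three about two distinct, nearby axes generate a dense subgroup of $\mathrm{SO}(3)$. Since $\xb_-$ is not round, the congruence must preserve the vertical axis.

Now compare the modes $3$ and $6$ of the two support functions, divide by $\eps$, and pass to the limit. This gives a transformation
\[
(t,\theta)\mapsto(\pm t,\ \pm\theta+\theta_0),
\]
with independent signs, that carries $f$ to $-f$. The mode $3$ requires $3\theta_0\in\pi\Z$. The mode $6$ then requires $\cos(\pm6\theta+\pi/4)=-\cos(6\theta+\pi/4)$ for all $\theta$, which is false for both signs.
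\end{proof}

\begin{remark}[What remains open]
By Grove's theorem, the two ovaloids have different Gau{\ss} curvature functions, so the curvature hypothesis in that theorem cannot be omitted. The construction gives smooth pairs. It does not decide whether there are real-analytic pairs, or whether an ovaloid can have a nontrivial continuous deformation that preserves its second fundamental form.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AEG} J.~A. Aledo, J.~M. Espinar, and J.~A. G\'alvez, \emph{The Codazzi equation for surfaces}, Adv. Math. \textbf{224} (2010), 2511--2530.

\bibitem{BHS} A.~I. Bobenko, T.~Hoffmann, and A.~O. Sageman-Furnas, \emph{Compact Bonnet pairs: isometric tori with the same curvatures}, Publ. Math. Inst. Hautes \'Etudes Sci. (2025).

\bibitem{Br} R.~L. Bryant, \emph{On surfaces with prescribed shape operator}, Results Math. \textbf{40} (2001), 88--121; arXiv:math/0107083.

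\bibitem{Br2} R.~L. Bryant, \emph{Hessianizability of surface metrics}, arXiv:2405.06998.

\bibitem{Ca} \'E.~Cartan, \emph{Les surfaces qui admettent une seconde forme fondamentale donn\'ee}, Bull. Sci. Math. \textbf{67} (1943), 8--32.

\bibitem{Er} P.~J. Erard, \emph{\"Uber die zweite Fundamentalform von Fl\"achen im Raum}, Dissertation, ETH Z\"urich, 1968.

\bibitem{Fe} E.~V. Ferapontov, \emph{Surfaces in 3-space possessing nontrivial deformations which preserve the shape operator}, arXiv:math/0107122.

\bibitem{GQRZ} M.~Ghomi, H.~Qiu, M.~Raffaelli, and Y.~Zhang, \emph{Nonrigidity of smooth tight surfaces}, arXiv:2611.17269.

\bibitem{Gr} V.~G. Grove, \emph{On closed convex surfaces}, Proc. Amer. Math. Soc. \textbf{8} (1957), 777--786.

\bibitem{Ha} R.~S. Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. (N.S.) \textbf{7} (1982), 65--222.

\bibitem{JS} V.~Jurdjevic and H.~J. Sussmann, \emph{Control systems on Lie groups}, J. Differential Equations \textbf{12} (1972), 313--329.

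\bibitem{Ko} J.~J. Kohn, \emph{Pseudo-differential operators and hypoellipticity}, Proc. Sympos. Pure Math. \textbf{23} (1973), 61--69.

\bibitem{KN} J.~J. Kohn and L.~Nirenberg, \emph{Non-coercive boundary value problems}, Comm. Pure Appl. Math. \textbf{18} (1965), 443--492.

\bibitem{Sc} R.~Schneider, \emph{Closed convex hypersurfaces with second fundamental form of constant curvature}, Proc. Amer. Math. Soc. \textbf{35} (1972), 230--233.

\bibitem{Si} U.~Simon, \emph{Characterizations of the sphere by the curvature of the second fundamental form}, Proc. Amer. Math. Soc. \textbf{55} (1976), 382--384.

\bibitem{SVVW} U.~Simon, K.~Voss, L.~Vrancken, and M.~Wiehe, \emph{Surfaces with prescribed Weingarten operator}, Banach Center Publ. \textbf{57} (2002).

\bibitem{SVWW} U.~Simon, L.~Vrancken, C.~P. Wang, and M.~Wiehe, \emph{Intrinsic and extrinsic geometry of ovaloids and rigidity}, in Geometry and Topology of Submanifolds~X, World Scientific, 2000.

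\bibitem{SJ} H.~J. Sussmann and V.~Jurdjevic, \emph{Controllability of nonlinear systems}, J. Differential Equations \textbf{12} (1972), 95--116.

\bibitem{Ve} S.~Verpoort, \emph{On the area functional of the second fundamental form of ovaloids}, arXiv:0709.1644.

\end{thebibliography}

\end{document}
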